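\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\II}{\operatorname{II}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\br}{\bar r}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-Uniqueness with Bounded Scalar Curvature]{Non-Uniqueness of the Ricci Flow Through a Singular Time with Bounded Scalar Curvature}
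\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Ricci flows on $K3\times S^1$ which become singular in finite time and can then be continued in as many different ways as we please. The continuations are smooth flows on closed manifolds, and the scalar curvature is bounded before and after the singular time. Some continuations preserve the manifold and others change its homology.
\end{abstract}

\maketitle

\section{Introduction}

The singular time of a compact mean curvature flow or Ricci flow can be read off from the speed of the metric, which is $\partial_tg=-2H\cdot\II$ in the first case and $\partial_tg=-2\Ric$ in the second:

\begin{theorem}[Cooper \cite{Coo}, \v{S}e\v{s}um \cite{Ses}] If $|\partial_tg|$ is bounded on $[0,T)$, $T<\infty$, then the flow extends smoothly past $T$.\end{theorem}

The extension problem asks whether it is enough to bound the speed of the volume form, that is, $|H|^2$ or the scalar curvature $R$. Cooper, whose proof adapts \v{S}e\v{s}um's, ends his paper with this question.

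For the mean curvature flow the answer is yes for embedded surfaces in $\RR^3$ \cite{LW}. It is no for hypersurfaces of large dimension \cite{Sto1} and for Lagrangians of dimension at least three \cite{SS}. For the Ricci flow it is yes in dimension three, for K\"ahler flows \cite{Zha}, and, by the recent preprint \cite{OA2}, in dimension four. It is no in sufficiently high dimension \cite{OA1}, by an analysis of the flows of \cite{Sto2}.

When smooth extension fails, one may still hope that the bound selects an extension \emph{through} the singular time. The singular set is small \cite{Bam}, and three-dimensional Ricci flows continue uniquely through all of their singularities \cite{KL,BKl}. The examples of non-uniqueness of Angenent and Knopf \cite{AK} are noncompact solitons, whose scalar curvature blows up like $1/|t|$. We will show that for the Ricci flow this weaker form of the extension problem also has a negative answer, already on closed five-manifolds.

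As in \cite{KL}, a \emph{Ricci flow spacetime} is a manifold with a submersive time function $t$, a vector field $\partial_t$ with $dt(\partial_t)=1$, and a metric $g$ on the slices $M_t$ such that $\Lie_{\partial_t}g=-2\Ric$.

\begin{definition} A \emph{continuation} of a Ricci flow on a closed manifold, defined for $-T\le t<0$, is a smooth Ricci flow spacetime over $[-T,T]$ such that:
\begin{enumerate}
\item the part $t<0$ is the given flow, and the part $t>0$ is a Ricci flow on a closed connected manifold;
\item the metric completion of $M_0$ adds finitely many points, and is the Gromov--Hausdorff limit of $M_t$ as $t\to0$ from either side.
\end{enumerate}\end{definition}

\begin{theorem}\label{main} Let $q\ge1$. For each sufficiently large integer $m$ there is a Ricci flow on $K3\times S^1$, defined for $-T\le t<0$, with
\[c|t|^{-m}\le\max|\Rm|\le C|t|^{-m},\]
which has $q+1$ continuations $(M^a_t,g_a(t))$, $a=0,\dots,q$, with the following properties.
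\begin{enumerate}
\item The scalar curvature of each continuation is bounded on the whole spacetime.
\item If $a\ne a'$, then $(M^a_t,g_a(t))$ and $(M^{a'}_t,g_{a'}(t))$ are not isometric for any small $t>0$.
\item For $t>0$, $M^a_t$ is diffeomorphic to $K3\times S^1$ if $a$ is even. If $a$ is odd, its second Betti number is $6$ instead of $22$.
\end{enumerate}\end{theorem}

Products with flat tori give the same behaviour in every dimension above five, with singular tori in place of singular points. By \cite{OA2} the dimension cannot be lowered. We prove no new result about the mean curvature flow; in particular, Cooper's question for closed embedded hypersurfaces of dimensions three to six is not settled here.

The flow is a family of Kummer surfaces over a circle with coordinate $y$. The size and direction of the Eguchi--Hanson pieces form a complex number $\zeta(y,t)$, which solves $\zeta_t=\zeta_{yy}$ to leading order. A complex solution can be nowhere zero for $t<0$ and vanish to high order at isolated points at $t=0$. The metric depends only on $\pm\zeta$. So at $t=0$ we may reverse the sign of $\zeta$ on one side of a zero without changing the metric, and each choice of signs has its own future.

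Eguchi--Hanson spaces were glued into four-dimensional Ricci flows in \cite{BK,DO}, and arise as singularity models in \cite{App}. Linear equations for a resolution parameter along a singular locus are familiar from $G_2$ geometry \cite{JK}. Our splitting into inner and outer problems is modelled on \cite{DPW}, and the removal of finitely many unstable modes on \cite{Vel}. As in \cite{OA1}, we bound $R$ by a barrier for its evolution equation.

\section{Preliminaries}

Let $G$ be a metric on the slices of a spacetime, let $\bt$ be a vector field with $dt(\bt)=1$, and put $E=\Lie_\bt G+2\Ric_G$. For $g=G+h$ let $W^k=g^{ij}(\Gamma(g)-\Gamma(G))^k_{ij}$. By DeTurck's computation, $\Lie_{\bt-W}g=-2\Ric_g$ if and only if
\begin{equation}\label{deturck}(\Lie_\bt-\Delta_L)h=-E+Q(h).\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $G$ and
\[Q(h)=(g^{ij}-G^{ij})\nabla_i\nabla_jh+\nabla h*\nabla h+\Rm*h*h,\]
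with coefficients smooth in $h$.

Identify $\RR^4$ with the quaternions and let $r=|x|$. Let $V_1,V_2,V_3$ be the vector fields $\mathbf{i}x,\bj x,\mathbf{k}x$, and let $\alpha_1,\alpha_2,\alpha_3$ be the dual forms on the spheres. For $\zeta=\eps^2e^{i\theta}\in\CC\setminus\{0\}$ put
\[u=(r^4+|\zeta|^2)^{1/2},\qquad \gamma_\zeta=\frac{r^2}{u}dr^2+u\sum_{i}\alpha_i^2-\frac1u(\re\zeta\,\alpha_1-\im\zeta\,\alpha_3)^2 .\]
The metric $\gamma_1$ on $(\RR^4\setminus\{0\})/\pm1$ is completed by a two-sphere, the \emph{bolt}, to the Ricci-flat Eguchi--Hanson space $X=T^*S^2$. The coordinate
\[z=\eps^{-1}e^{-\bj\theta/2}x\]
identifies $\gamma_\zeta$ with $\eps^2\gamma_1$. The volume form of $\gamma_\zeta$ is Euclidean, $\gamma_{-\zeta}=\gamma_\zeta$, and $x\mapsto\bj x$ is an isometry which reverses the orientation of the bolt. The vector fields $r\partial_r$, $r^2u^{-1}V_2$, $r^2u^{-1}V_3$ are smooth across the bolt.

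For $\zeta=\eps^2$ define
\[o_1=\tfrac12\eps\,\partial_\eps\gamma_\zeta,\qquad o_2=\tfrac12\Lie_{r^2u^{-1}V_2}\gamma_\zeta,\qquad o_3=\tfrac12\Lie_{r^2u^{-1}V_3}\gamma_\zeta,\]
and for other $\zeta$ rotate these tensors along with the metric. The formulas of \cite[Section 2]{BK} show that they are pointwise orthogonal, of norm $2\eps^4u^{-2}$. The map $\bj$ preserves $o_1,o_2$ and reverses $o_3$.

\begin{lemma}\label{EH} On $(X,\gamma_1)$ the following hold.
\begin{enumerate}
\item The $o_i$ are trace-free and divergence-free, and span the $L^2$ kernel of $\Delta_L$.
\item $\Delta_L\le0$, and every solution of $\Delta_Lh=0$ with $|h|\le Cu^{-3/4}$ lies in $L^2$.
\item $-\Delta u^{-3/4}\ge\frac34u^{-7/4}$.
\end{enumerate}\end{lemma}
\begin{proof} For (1) see \cite{Biq} and \cite[Proposition 2.1]{BK}.

Since $X$ is hyperk\"ahler, $S^2T^*X$ is the sum of a trivial line bundle and three copies of $\Lambda^-$, on which $-\Delta_L$ is the Hodge Laplacian. So $\Delta_L\le 0$, and the trace of $h$ vanishes by the maximum principle. If $\psi$ is one of the other components, then $\psi=O(r^{-3/2})$ and $\nabla\psi=O(r^{-5/2})$, so integration by parts gives $d\psi=0$. The metric is Euclidean up to $O(r^{-4})$, so $\psi=r^{-2}\psi_0+O(r^{-3})$ with $\psi_0$ constant, and correspondingly for $\nabla\psi$. Now $d\psi=0$ forces $\psi_0=0$. This proves (2).

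Part (3) follows from $\Delta f(u)=4u^{-1}\big((u^2-1)f''+2uf'\big)$.\end{proof}

Fix a smooth positive function $r$ on $\RR^4\setminus5\ZZ^4$ which equals the distance to $5\ZZ^4$ where that distance is at most $1$, and is at least $1$ elsewhere. We take it invariant under the group $\mathcal G$ generated by $\bj$ and the translations in $5\ZZ^4$. For $y\in\RR$ and $|t|\le t_0\le1$ put
\[\ell=\big((2-2\cos y)^2+t^2\big)^{1/4},\qquad\rho=(r^4+\ell^4)^{1/4}.\]
Thus $\rho$ is comparable to the parabolic distance to $5\ZZ^4\times2\pi\ZZ\times\{0\}$. Let $\Delta_0$ be the flat Laplacian in $(x,y)$.

\begin{lemma}\label{heat} Let $\nu>2$, $\nu\notin\ZZ$, and $|f|\le\rho^{\nu-2}(\rho/r)^{3/2}$.
\begin{enumerate}
\item If $f$ is defined on $(\RR^4/5\ZZ^4)\times(\RR/2\pi\ZZ)\times[-t_0,0)$, then $(\partial_t-\Delta_0)k=f$ has a solution with $|k|\le C\rho^\nu$. Its initial value is a trigonometric polynomial of bounded degree and size. It depends linearly on $f$, and continuously under dominated convergence.
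\item If $0<\tau<t_0$ and $|k(\cdot,\tau)|\le\rho^\nu$, then the bounded solution on $[\tau,t_0]$ satisfies $|k|\le C\rho^\nu$, with $C$ independent of $\tau$.
\end{enumerate}
The same holds for functions of $(y,t)$ with $|f|\le\ell^{\nu-2}$ and $\ell$ in place of $\rho$.\end{lemma}
\begin{proof} The heat flow of $r^{-3/2}$ for a time $\sigma\le 2$ is at most $C\sigma^{-3/4}$.

(1) Let $k_n$ be the solution with zero initial value whose source is the restriction of $f$ to $2^{-n}\le\rho<2^{1-n}$. This source acts for a time at most $C4^{-n}$, so $|k_n|\le C2^{-n\nu}$. Since $k_n$ is caloric where $\rho<2^{-n}$, its Taylor polynomial $T_n$ at the origin, of parabolic degree less than $\nu$, is caloric. Interior estimates give, near the origin,
\[|k_n-T_n|\le C2^{-n\nu}\min\{(2^n\rho)^{\lfloor\nu\rfloor},(2^n\rho)^{\lceil\nu\rceil}\}.\]
The series $\sum T_n$ converges, and summing gives $|\sum k_n-\sum T_n|\le C\rho^\nu$. Choose a trigonometric polynomial, linearly in $\sum T_n$, with the same spatial jet at the origin as $\sum T_n(\cdot,0)$. Evolve it backwards by the heat equation and subtract it from $\sum k_n$.

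(2) For $0\le t'\le t$ we have $\rho(x',y',t')\le C(\rho(x,y,t)+|x-x'|+|y-y'|)$, and $t\le\rho^2$. By Duhamel's formula and the Gaussian decay of the heat kernel,
\[|k|\le C\rho^\nu+C\rho^{\nu-1/2}\int_0^t\sigma^{-3/4}d\sigma\le C\rho^\nu .\]
The proof for functions of $(y,t)$ is the same.\end{proof}

\section{Eguchi--Hanson Fibres and the Heat Equation}

Put $Z=\frac12(1-r^2/u)V_2$. For $c\in\CC$, let $D_c$ be the sum of $\im(c/\zeta)Z$ and the derivative in $\zeta$ in the direction $c$ at fixed $x$. In the coordinates $(z,\zeta)$,
\[D_c=\partial_c-\tfrac12\re(c/\zeta)\,r\partial_r-\tfrac12\im(c/\zeta)\,r^2u^{-1}V_2,\]
so $D_c$ is smooth across the bolt. From the definitions,
\[\Lie_{D_c}\gamma=o[c]:=\re(c/\zeta)\,o_1-\im(c/\zeta)\,o_2,\]
\begin{equation}\label{flat}\langle o[c],o[c']\rangle=4|\zeta|^2u^{-4}\re(c\bar c'),\qquad\int_X\langle o[c],o[c']\rangle\dvol=\pi^2\re(c\bar c').\end{equation}

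Given a nowhere vanishing $\zeta(y,t)$, put $\bn=\partial_y+\theta_yZ$ and $\hat\bt=\partial_t+\theta_tZ$. Let $\hat G$ be the five-dimensional metric which is $\gamma_\zeta$ on the fibres and has $\bn$ as unit normal to them. Tensors on the fibres are extended by zero on $\bn$.

\begin{proposition}\label{adiabatic} We have $\Lie_{\hat\bt}\hat G+2\Ric_{\hat G}=o[\zeta_t-\zeta_{yy}]+S$, where $S$ is quadratic in the first derivatives of $\zeta$,
\[|S|\le C\big(|\zeta_y/\zeta|^2+u^{1/2}|\zeta_y/\zeta||\zeta_t/\zeta|\big)|\zeta|^2u^{-2},\]
and $\int_X\langle S,o[c]\rangle\dvol=0$ for every $c$.\end{proposition}
\begin{proof} The fibres are Ricci-flat, and $P=\Lie_\bn\gamma=o[\zeta_y]$ is trace-free and divergence-free. By the Gauss, Codazzi and Riccati equations, $2\Ric$ equals $-\Lie_\bn P+P\circ P$ on the fibres, has no mixed part, and equals $-\frac12|P|^2$ on $(\bn,\bn)$.

The tensor $\Lie_{\hat\bt}\hat G$ equals $o[\zeta_t]$ on the fibres, vanishes on $(\bn,\bn)$, and has mixed part $-\gamma([\hat\bt,\bn],\cdot)$. Here $[\hat\bt,\bn]=\theta_y\partial_tZ-\theta_t\partial_yZ$ up to sign, which has length at most $C|\zeta_y||\zeta_t|u^{-3/2}$. Finally $\Lie_\bn P=o[\zeta_{yy}]+\Lie_{D_c}o[c]$ with $c=\zeta_y$. This gives the formula and the bound.

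For the orthogonality, consider
\[B(c_1,c_2,c_3)=\int_X\big\langle\Lie_{D_{c_1}}o[c_2]-o[c_1]\circ o[c_2],\,o[c_3]\big\rangle\dvol .\]
Differentiating the second identity of \eqref{flat} shows that $B$ is antisymmetric in $c_2,c_3$. The difference $\Lie_{D_{c_1}}o[c_2]-\Lie_{D_{c_2}}o[c_1]$ is the Lie derivative of $\gamma$ along a vertical field of size $O(r^{-3})$, so it is orthogonal to the divergence-free $o[c_3]$. Hence $B$ is symmetric in $c_1,c_2$. These two symmetries force $B=0$.\end{proof}

We now choose the model solutions. Let $d=2m-1$, let $\delta>0$ be small, and let $A(y,t)$ be the trigonometric polynomial with $A_t=A_{yy}$ and $A(y,0)=(2-2\cos y)^m$. Put
\[\zeta^0=\delta^d(A_y+iA)\qquad\text{for }t\le0.\]
On the circle $S^1=\RR/2\pi q\ZZ$ this has $q$ zeros at $t=0$. Select $a$ of them and call these \emph{flipped}. Let $\varsigma=\pm1$ be locally constant on $\RR\setminus2\pi\ZZ$ and change sign exactly over the flipped zeros. For $t>0$, let $\zeta^0$ be the heat flow of $\varsigma\zeta^0(\cdot,0)$. It is periodic for even $a$ and antiperiodic for odd $a$. Up to sign it is smooth across $t=0$ wherever $\ell>0$. Everything below is local in $y$ or unaffected by this sign.

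\begin{lemma}\label{model} If $t_0$ is small, then for $|t|\le t_0$ and $j\le8$,
\[|\zeta^0|\ge c\,\delta^d\ell^{d+1},\qquad|\partial_y^j\zeta^0|\le C\delta^d\ell^{d-j}.\]
Near a flipped zero, $|\zeta^0|\ge c\,\delta^d\ell^d$ for $t>0$. If $y\in2\pi\ZZ$, and either $t<0$ or $y$ is not flipped, then $|\zeta^0(y,t)|\le C\delta^d|t|^m$.\end{lemma}
\begin{proof} The upper bounds follow from Taylor's theorem for $t\le0$ and from the heat kernel for $t>0$. Away from $2\pi\ZZ$ we have $A(y,0)>0$, so it suffices to work near $y=0$.

Let $h_j$ be the heat polynomial with $h_j(y,0)=y^j$. If $t\le0$, or if $0$ is not flipped, then
\[\pm\delta^{-d}\zeta^0=\big(2m\,h_d+O(\ell^{d+2})\big)+i\big(h_{d+1}+O(\ell^{d+3})\big).\]
Consecutive Hermite polynomials have no common zero, and $h_{d+1}>0$ for $t>0$. By homogeneity $\ell|h_d|+|h_{d+1}|\ge c\ell^{d+1}$. Also $h_d(0,t)=0$. This gives the first and last claims in these cases.

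If $0$ is flipped and $t>0$, the real part of $\pm\delta^{-d}\zeta^0$ is the heat flow of $2m|y|^d$, up to $O(\ell^{d+2})$. That heat flow is at least $c\ell^d$.\end{proof}

Let $Y=(\RR^4/10\ZZ^4)/\pm1$, which has sixteen singular points. Remove them from $Y\times S^1\times[-t_0,t_0]$. Over each $(y,t)$ with $\ell>0$, insert sixteen bolts using the coordinate $z$ defined by $\zeta^0(y,t)$. A change of sign of $\zeta^0$ replaces $z$ by $\bj z$, so this defines a smooth manifold $\mathcal M$. Its slices are closed for $t\neq0$, and the sets $\{\rho\ge\eta\}$ are compact. All our tensors will be $\mathcal G$-invariant, so we describe them near one of the sixteen points.

From now on
\[\eps=|\zeta^0|^{1/2},\quad\br=(r^4+\eps^4)^{1/4},\quad s=\delta\rho,\quad\mu=s^{d/2},\quad\lambda=(\delta\ell)^3 .\]
When estimating a function of $(y,t)$ we evaluate $s$ and $\mu$ at $r=0$. The \emph{neck} is the region $r\le4\lambda$; there $\rho$ is comparable to $\ell$ and $\eps\ll\lambda$. By Lemma \ref{model},
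\begin{equation}\label{scales}\eps\le C\mu,\qquad c\,s^{1/2}\mu\le\br\le C\rho .\end{equation}

Constants may depend on $d$ and $q$ but not on $\delta$, and $o(1)$ denotes a quantity tending uniformly to zero with $\delta$. We write $f\prec f'$ if $|f|\le Cs^{-n}f'$, where $n$ is an \emph{absolute} constant, independent of $d$. For instance $\mu\prec\eps\prec\mu$ and $\lambda^{-1}\prec1$ in the neck. Only finitely many such estimates occur. We choose $d$ large and then $\delta$ small, so that each estimate $f\prec\mu^\sigma$ below implies $|f|\le\mu^{\sigma-1/20}$.

The H\"older exponent is $\alpha=1/10$. At a point of $\mathcal M$, $\|h\|_j$ denotes the scale-invariant parabolic $C^{j,\alpha}$ norm on the backward box of radius $c\br$, cut off at the initial time. We use the coordinates $(x,y,t)$ if $r\ge3\eps$ and $(z,y,t)$ otherwise. For functions of $(y,t)$, the norms $\|\cdot\|_{j,\ell}$ and $\|\cdot\|_{j,\eps}$ are defined likewise on boxes of radius $c\ell$ and $c\eps$.

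Call $\xi(y,t)$ \emph{admissible} if it has the periodicity of $\zeta^0$ and
\[\|\xi\|_{2,\ell}\le\mu^{5/2},\qquad\|\xi\|_{3,\ell}\le\mu^{7/4}.\]
Write $\zeta=\zeta^0+\xi=\zeta^0e^v$. Then $\|v\|_{2,\ell}\prec\mu^{1/2}$ and $\|v\|_{3,\ell}\prec\mu^{-1/4}$. The derivatives of $\log\zeta^0$ of parabolic order $j$ are $O(\ell^{-2j})$, while $\br\le C\delta^3\ell^3$ in the neck. So on a box in the neck, $\log\zeta$ is within $o(1)$ of a constant in the norm $\|\cdot\|_2$, and
\begin{equation}\label{slow}\begin{gathered}\|\zeta_y/\zeta\|_0\le C\ell^{-2},\qquad\|\zeta_t/\zeta\|_0+\|\zeta_{yy}/\zeta\|_0\le C\ell^{-4},\\
\br\|\zeta_y/\zeta\|_2+\br^2\|\zeta_t/\zeta\|_1\le o(1)+\br^3\mu^{-1/3}.\end{gathered}\end{equation}

Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\beta=1-\chi(r/\eps)$ and $\chi_\lambda=\chi(r/\lambda)$. The map $x\mapsto e^{\bj(1-\beta)\im v/2}x$ is the identity for $r\ge2\eps$. Near the bolt it is a dilation from the $z$-coordinate of $\zeta^0$ to that of $\zeta$. We use it to pull $\hat G,\hat\bt,\bn,S,o[c]$ back to $\mathcal M$. With $G_0$ the flat metric, set
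\[G=G_0+\chi(r/2\lambda)(\hat G-G_0),\qquad\bt=\partial_t+\chi(r/2\lambda)(\hat\bt-\partial_t).\]

\begin{lemma}\label{background} Uniformly for admissible $\xi$:
\begin{enumerate}
\item For fixed $\Lambda$, on boxes in $\{\br\le\Lambda\eps\}$ rescaled by $\eps$, we have $G\to\gamma_1+dy^2$ in $C^{2,\alpha}$ and $\bt\to\partial_t$ in $C^{1,\alpha}$ as $\delta\to0$, in the coordinates $(z,y,t)$.
\item Where $r\ge3\eps$, we have $\|G-G_0\|_2+\br\|\bt-\partial_t\|_1\le C(\eps/r)^3$.
\item $E=\chi_\lambda\big(o[\xi_t-\xi_{yy}]+S\big)+E'$, where $E'$ is supported in $\lambda\le r\le4\lambda$ and
\[\|\chi_\lambda S\|_0\le C\ell^{-4}(\eps/\br)^4,\qquad\|E'\|_0\prec\mu^{11/3}.\]
\end{enumerate}\end{lemma}
\begin{proof} In the coordinates $(z,y,t)$, the rescaled $G$ and $\bt$ are smooth functions of $z$, of $v$, of the ratio of $\eps$ to its value at the centre of the box, and of the rescaled first derivatives of $v$ and $\log\zeta^0$. So (1) follows from \eqref{slow}.

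For $r\ge2\eps$, the tensors $\gamma_\zeta-G_0|_{\text{fibre}}$ and $Z/r$ are smooth functions of $x/r$ and $\zeta/r^2$, of size $(\eps/r)^4$. By \eqref{slow} the left side of (2) is at most $C(\eps/r)^4(1+r^3\mu^{-1/3})$ in the neck, and it vanishes outside. This proves (2). It also shows that $\|E\|_0\prec\mu^{11/3}$ where $\lambda\le r\le4\lambda$. The rest of (3) is Proposition \ref{adiabatic} together with \eqref{slow}.\end{proof}

\begin{lemma}\label{barrier} We have $(\bt-\Delta_G)\br^{-3/2}\ge-C$. For each $\nu>0$ there is a constant $b$ such that, for small $\delta$,
\[(\bt-\Delta_G+b\rho^{-2})(s^\nu\br^{-3/2})\ge\tfrac14s^\nu\br^{-7/2}.\]
Both inequalities also hold for $g=G+h$ and $\bt-W$, if $\|h\|_2=o(1)$.\end{lemma}
\begin{proof} We claim that $(\bt-\Delta)\br^{-3/2}\ge\frac12\br^{-7/2}$ where $r\le1$. For $\br\ge\Lambda\eps$ with $\Lambda$ large, this follows from Lemma \ref{background}(2) and $-\Delta_0r^{-3/2}=\frac34r^{-7/2}$. For $\br\le\Lambda\eps$ it follows from Lemma \ref{background}(1) and Lemma \ref{EH}(3). Where $r\ge1$, all terms are bounded.

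Since $|\nabla\rho|\le C$ and $|\bt\rho|+|\Delta\rho|\le C/\br$, derivatives falling on $s^\nu$ contribute at most $C(\rho\br)^{-1}\le\frac14\br^{-2}+C\rho^{-2}$ times $s^\nu\br^{-3/2}$.\end{proof}

\section{The Linearized Flow is Bounded}

Put $K=\frac74d-5$ and
\[w=s^K\br^{-3/2}=s^{-5}\mu^{7/2}\br^{-3/2}.\]
By \eqref{scales}, $w\prec\mu^2$. For a symmetric tensor $\varphi$, define $p(\varphi)(y,t)\in\CC$ by integration over one Eguchi--Hanson fibre:
\[\re\big(p(\varphi)\bar c\big)=\pi^{-2}\int\chi_\lambda\langle\varphi,o[c]\rangle\dvol\qquad\text{for all }c\in\CC.\]
With $b$ given by Lemma \ref{barrier} for $\nu=K$, consider the operator
\[\mathcal P\varphi=(\Lie_\bt-\Delta_L)\varphi+\eps^{-2}\chi_\lambda\,o[p(\varphi)]+b\beta^2\rho^{-2}\varphi .\]
The two extra terms damp the kernel and the far field. They will be paid back through the equations for $\xi$ and for an outer correction.

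In this section $\xi$ is admissible and $[t_1,t_2]\subset[-t_0,t_0]$ does not contain $0$. On such an interval $\mathcal P$ is a bounded perturbation of a linear parabolic operator with H\"older coefficients on a closed manifold. Its initial value problem is therefore uniquely solvable.

\begin{proposition}\label{linear} If $\varphi$ is $\mathcal G$-invariant, $\|\mathcal P\varphi\|_0\le\br^{-2}w$ and $\|\varphi(t_1)\|_2\le w$, then $\|\varphi\|_2\le Cw$. The constant does not depend on $\xi$, $t_1$, $t_2$ or small $\delta$.\end{proposition}

The proof is by blow-up, so we first treat the limit problem. There $\zeta=1$ and $p$ is defined without a cutoff.

\begin{lemma}\label{liouville} Let $\varphi$ be a $\bj$-invariant solution of $\varphi_t=\Delta_L\varphi-o[p(\varphi)]$ on $X\times\RR\times(-\infty,0]$ with $|\varphi|\le u^{-3/4}$. Then $\varphi=0$.\end{lemma}
\begin{proof} Pairing with $o[c]$ gives $p_t=p_{yy}-p$. As $p$ is bounded and ancient, $p=0$. So $\varphi_t=L\varphi+\varphi_{yy}$, where $L$ is the Lichnerowicz Laplacian of $X$ on the two-tensor, one-form and scalar components of $\varphi$. We have $L\le0$.

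By interior estimates, every derivative of $\varphi$ of positive order is bounded in $L^2(X)$, uniformly in $(y,t)$. The squared $L^2(X)$ norms $I$ of $\varphi_y$ and $J$ of $\varphi_{yy}$ satisfy $I_t-I_{yy}\le-2J$ and $J_t-J_{yy}\le0$. The maximum principle for $I+2(t-t')J$ gives $2(t-t')J\le\sup I$. Letting $t'\to-\infty$ shows $\varphi_{yy}=0$, and so $\varphi_y=0$ because $\varphi$ is bounded.

Now $\varphi_t(t)=e^{(t-t')L}\varphi_t(t')$. The spectral theorem gives $\|\varphi_{tt}\|_{L^2}\le C/(t-t')$, and in the same way $\varphi_t=0$. Thus $L\varphi=0$. The one-form and scalar components vanish by the maximum principle. By Lemma \ref{EH}, $\varphi$ is a combination of the $o_i$. Invariance under $\bj$ excludes $o_3$, and $p=0$ excludes $o_1$ and $o_2$.\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}] Let $N=\max|\varphi|/w$. Integration gives $|p(\varphi)|\le CNs^K\eps^{1/2}$, so
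\begin{equation}\label{nonlocal}|\eps^{-2}\chi_\lambda o[p(\varphi)]|\le CN(\eps/\br)^{1/2}\br^{-2}w .\end{equation}
The local estimates for bounded sources give $\|\varphi\|_1\le C(N+1)w$. Hence $\|p\|_{0,\eps}\le C(N+1)s^K\eps^{1/2}$. Passing from boxes of radius $c\eps$ to boxes of radius $c\br$ costs a factor $(\br/\eps)^\alpha$, which the factor $(\eps/\br)^{1/2}$ absorbs. The Schauder estimates now give $\|\varphi\|_2\le C(N+1)w$. It remains to bound $N$.

Where $\br\ge\Lambda\eps$ with $\Lambda\geq4$, Lemma \ref{background}(2) and \eqref{nonlocal} give, at points with $\varphi\neq0$,
\[(\bt-\Delta+b\rho^{-2})|\varphi|\le(1+C\Lambda^{-1/2}N)\,\br^{-2}w .\]
If $|\varphi|/w$ attains its maximum there at a time $t>t_1$, Lemma \ref{barrier} yields $N/4\le1+C\Lambda^{-1/2}N$. Fix $\Lambda$ so large that this forces $N\le8$.

If the proposition fails, there are solutions with $\delta\to0$ and $N\to\infty$, and their maxima are attained at points with $\br\le\Lambda\eps$. Rescale about these points by $\eps$, and divide $\varphi$ by the value of $Ns^K\eps^{-3/2}$ there. By Lemma \ref{background}(1) and the Schauder bound, a subsequence converges locally to a nonzero $\bj$-invariant tensor on $X\times\RR$ bounded by $u^{-3/4}$. The source and the term $b\beta^2\rho^{-2}\varphi$ disappear in the limit, and $p$ converges by dominated convergence.

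If the rescaled initial times stay bounded, the limit has zero initial value, and we extend it by zero to earlier times. In either case we contradict Lemma \ref{liouville}.\end{proof}

The bound $\|\varphi\|_2\le w$ gives only $p(\varphi)\prec\mu^4$. We need one more power of $\mu$.

\begin{lemma}\label{gain} Suppose $\|\varphi\|_2\le w$ and $p(\mathcal P\varphi)\prec\mu^3$. If $\|p(\varphi)\|_{1,\eps}\prec\mu^5$ at time $t_1$, then the same holds on $[t_1,t_2]$.\end{lemma}
\begin{proof} On the support of $\chi_\lambda$ we have $G=\hat G$. By \eqref{slow}, $P=\Lie_\bn\gamma$ satisfies $|P|+|\Lie_\bn P|+\br|\nabla P|\prec1$. So the restriction of $(\Lie_\bt-\Delta_L)\varphi$ to the fibres is
\[(\Lie_\bt-\Lie_\bn^2-\Delta_L^{\gamma})\varphi^{\mathrm v}\]
up to an error $\prec\br^{-1}w$, where $\varphi^{\mathrm v}$ is the restriction of $\varphi$.

Pair this with $\chi_\lambda o[c]$, $|c|=1$, and integrate over the fibre. The tensor $\chi_\lambda o[c]$ and its derivatives by $\Lie_\bt$, $\Lie_\bn$, $\Lie_\bn^2$ are all $\prec\eps^2\br^{-4}$. The fields $\bt$ and $\bn$ preserve the fibre volume. So the error above, and the errors made in taking $\Lie_\bt$ and $\Lie_\bn^2$ out of the integral, are
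\[\prec\int\br^{-1}w\,\eps^2\br^{-4}\dvol\prec\mu^3 .\]
Since $\Delta_L^\gamma o[c]=0$, the term $\Delta_L^\gamma$ contributes only through derivatives of $\chi_\lambda$, and is $\prec\mu^{11/2}$. The term $b\beta^2\rho^{-2}\varphi$ contributes $\prec\mu^4$. By \eqref{flat}, $p(\chi_\lambda o[c])=\kappa c$ with $\frac12\le\kappa\le1$. Hence $p=p(\varphi)$ satisfies
\[p_t-p_{yy}+\kappa\eps^{-2}p\prec\mu^3 .\]

Now $\kappa\eps^{-2}\ge cs^{-d}$, which is much larger than $\ell^{-2}$. So $Cs^{-n}\mu^5$ is a barrier for $|p|$, for a suitable absolute $n$. Thus $p\prec\mu^5$ and $p_t-p_{yy}\prec\mu^3$. The local $C^{1,\alpha}$ estimate on boxes of radius $c\eps$ finishes the proof.\end{proof}

\section{The Curvature Blows Up}

We look for $h=\varphi+\beta k$, where $k$ is a tensor on the flat orbifold $Y\times S^1$. Put
\[F_k=(\Lie_\bt-\Delta_L)(\beta k)-\beta(\partial_t-\Delta_0)k,\qquad F=-\chi_\lambda S-E'+Q(h)-F_k,\]
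and consider the system
\begin{align}
\mathcal P\varphi&=F,\label{inner}\\
(\partial_t-\Delta_0)k&=b\beta\rho^{-2}\varphi,\label{outer}\\
\xi_t-\xi_{yy}&=\eps^{-2}p(\varphi).\label{param}\end{align}
Add $\beta$ times \eqref{outer} to \eqref{inner}, and use \eqref{param} and Lemma \ref{background}(3). The result is \eqref{deturck}. So a solution of the system gives a Ricci flow.

\begin{proposition}\label{past} The system has a $\mathcal G$-invariant solution on $[-t_0,0)$, $2\pi$-periodic in $y$, with
\begin{equation}\label{bounds}\begin{gathered}\|\varphi\|_2\le o(1)\,w,\qquad\|k\|_2\le Cs^K\rho^{-3/2},\qquad\|p(\varphi)\|_{1,\eps}\prec\mu^5,\\
|\xi|\le C\mu^{29/10},\qquad\|\xi\|_{2,\ell}\prec\mu^{29/10},\qquad\|\xi\|_{3,\ell}\prec\mu^{19/10}.\end{gathered}\end{equation}
Here the norm of $k$ is taken in the coordinates $(x,y,t)$.\end{proposition}
\begin{proof} Let $\mathcal K$ be the set of invariant periodic pairs $(\varphi,\xi)$ with $\|\varphi\|_2\le w$ and $\xi$ admissible. It is convex, and compact under locally uniform convergence. We define a map $(\varphi,\xi)\mapsto(\varphi',\xi')$ in three steps, using $\xi$ to define $G$, $\bt$, $p$ and $\mathcal P$.

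\emph{Step 1.} The source in \eqref{outer} is at most $Cs^K\rho^{-2}r^{-3/2}$. As $d$ is odd, $K-\frac32$ is not an integer. Solve \eqref{outer} by Lemma \ref{heat}(1) and average over the powers of $\bj$. The lemma and the Schauder estimates give $\|k\|_2\le Cs^K\rho^{-3/2}$. In particular $\|h\|_2\le Cw$.

\emph{Step 2.} By Lemma \ref{background},
\begin{gather*}\|\chi_\lambda S\|_0\le Cs\,\br^{-2}w,\qquad\|E'\|_0\prec\mu^{11/3},\qquad\|Q(h)\|_0\le C\br^{-2}w^2,\\
\|F_k\|_0\le C\br^{-2}(\eps/\br)^3s^K\rho^{-3/2}\le C(\eps/\rho)^{3/2}\br^{-2}w .\end{gather*}
Since $\br^{-2}w\ge\mu^{7/2}$ on the support of $E'$, we get $\|F\|_0\le o(1)\br^{-2}w$. Solve $\mathcal P\varphi'=F$ with $\varphi'(-t_0)=0$. Proposition \ref{linear} gives $\|\varphi'\|_2\le o(1)w$.

Next we estimate $p(F)$. By the orthogonality in Proposition \ref{adiabatic}, only the region $r\ge\lambda$ contributes to $p(\chi_\lambda S)$, so $p(\chi_\lambda S)\prec\mu^6$. Integrating the other three bounds against $\eps^2\br^{-4}$ gives
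\[p(E')\prec\mu^{17/3},\qquad p(Q(h))\prec\mu^4,\qquad p(F_k)\prec\mu^{7/2}.\]
So Lemma \ref{gain} applies, and $\|p(\varphi')\|_{1,\eps}\prec\mu^5$.

\emph{Step 3.} The function $f=\eps^{-2}p(\varphi')$ therefore satisfies
\[f\prec\mu^3,\qquad\|f\|_{0,\ell}\prec\mu^{3-\alpha},\qquad\|f\|_{1,\ell}\prec\mu^{2-\alpha}.\]
Solve $\xi'_t-\xi'_{yy}=f$ by Lemma \ref{heat}(1) with $\nu=29d/20\notin\ZZ$. The lemma and the Schauder estimates give the second line of \eqref{bounds} for $\xi'$. In particular $\xi'$ is admissible, and $(\varphi',\xi')\in\mathcal K$.

The map is continuous. Indeed, convergence in $\mathcal K$ implies local convergence of two derivatives of $\varphi$ and three of $\xi$. The operators of Lemma \ref{heat} are continuous under dominated convergence. Every subsequential limit of the $\varphi'$ solves the limiting linear problem, whose solution is unique. The Schauder--Tychonoff theorem now gives a fixed point.\end{proof}

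By \eqref{bounds}, the solution extends to the slice $t=0$ of $\mathcal M$ with the same bounds.

\section{The Flow Has Many Continuations}

Fix a choice of flipped zeros. The solution of Proposition \ref{past} does not depend on this choice.

\begin{proposition}\label{future} The solution extends to all of $\mathcal M$, with $\xi(\cdot,0)$ replaced by $\varsigma\xi(\cdot,0)$, and satisfies bounds of the form \eqref{bounds}. It is smooth for $|t|<t_0$.\end{proposition}
\begin{proof} The slice $t=0$ is not compact, so we first start at a time $\tau>0$. Let $\eta>0$ be small and let $y^*$ be the distance from $y$ to $2\pi\ZZ$. Multiply $\varphi(\cdot,0)$ and $k(\cdot,0)$ by $1-\chi(r/\eta)\chi(y^*/\eta)$, and multiply $\varsigma\xi(\cdot,0)$ by $1-\chi(4y^*/\eta)$.

These cutoffs vary on the scale $\rho$. In the neck the first one depends only on $y$, and the second equals $1$ wherever the first is nonzero. Hence $p(\varphi)$ is simply multiplied by the first cutoff and by $\varsigma$. So the new data satisfy \eqref{bounds}, with constants independent of $\eta$, and they have compact support.

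Carry these data to time $\tau$, keeping $k$ and $\xi$ constant in time and moving $\varphi$ by the flow of the smooth field $\bt$ that belongs to $\xi=0$. If $\tau=\tau(\eta)$ is small enough, they still satisfy \eqref{bounds}, with the constants doubled.

Now repeat the proof of Proposition \ref{past} on $[\tau,t_0]$ with these initial data. We drop the $2\pi$-periodicity, use Lemma \ref{heat}(2) in place of Lemma \ref{heat}(1), and require members of $\mathcal K$ to have the given value $\xi(\tau)$. The set $\mathcal K$ is nonempty, since it contains $\varphi=0$ paired with the heat flow of $\xi(\tau)$. The bounds \eqref{bounds} at time $\tau$ are what Proposition \ref{linear}, Lemma \ref{gain} and Lemma \ref{heat}(2) require of the initial data. We obtain solutions satisfying \eqref{bounds} uniformly in $\eta$.

Let $\eta\to0$. The bounds hold up to the initial time, so a subsequence converges on compact subsets of $\mathcal M\cap\{t\ge0\}$ to a solution with the required value at $t=0$.

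The system is unchanged when $\zeta^0$ and $\xi$ both change sign. So it is the same system on the two sides of $t=0$. The spatial derivatives match there, and by the equations so do the time derivatives. Thus $\varphi,k\in C^{2,\alpha}$ and $\xi\in C^{3,\alpha}$ locally on $\mathcal M$.

Suppose $\varphi,k\in C^{j,\alpha}$ and $\xi\in C^{j+1,\alpha}$ with $j\ge2$. Then $p(\varphi)\in C^{j,\alpha}$, so \eqref{outer} and \eqref{param} give $k,\xi\in C^{j+2,\alpha}$. Equation \eqref{inner} has principal part $\partial_t-g^{il}\nabla_i\nabla_l$, and its other terms are now in $C^{j-1,\alpha}$. So $\varphi\in C^{j+1,\alpha}$, and smoothness follows by induction.\end{proof}

Put $T=t_0/2$ and $g=G+h$. Over $[-T,T]$, the manifold $\mathcal M$ with the metric $g$ and the time field $\bt-W$ is a smooth Ricci flow spacetime. Its parts $t<0$ and $t>0$ have closed slices, so the flow of $\bt-W$ turns each of them into an ordinary Ricci flow.

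\begin{proposition}\label{scalar} The scalar curvature of $g$ is bounded on $\mathcal M\cap\{|t|\le T\}$.\end{proposition}
\begin{proof} The proof of Proposition \ref{adiabatic} and \eqref{slow} give $|\Ric_G|\le C\ell^{-4}(\eps/\br)^4$ for $r\le2\lambda$. In the rest of the neck $\Ric_G\prec\mu^{11/3}$, and outside it $G$ is flat. Together with $\|h\|_2\le Cw$ this gives $|\Ric_g|\le C\br^{-2}w$. By \eqref{scales},
\[|\Ric_g|^2\prec\mu^{7/2}\br^{-7/2},\qquad R\prec\mu^{3/2}\br^{-3/2}.\]

Write $\Box=\bt-W-\Delta_g$, so that $\Box R=2|\Ric_g|^2$. Let $U=\mu^3\br^{-3/2}$. Both $U$ and $\rho^{-2}U$ are $\prec\mu^{3/2}$, and so they are bounded. Lemma \ref{barrier} gives a constant $C_1$ with
\[\Box(U+C_1t)>2|\Ric_g|^2,\qquad\Box\Phi\ge0\quad\text{for}\quad\Phi=\br^{-3/2}+C_1(t+T).\]

For $\sigma>0$, the functions $\pm R-U-C_1t-\sigma\Phi$ are strict subsolutions. They tend to $-\infty$ as $\rho\to0$, because $R=o(\br^{-3/2})$ and $\br\to0$ there. So they attain their maxima, and do so on the closed slice $t=-T$. Letting $\sigma\to0$ bounds $|R|$.\end{proof}

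\begin{proof}[Proof of Theorem \ref{main}] For each $a=0,\dots,q$, flip $a$ of the zeros and apply Proposition \ref{future}. The resulting spacetimes agree for $t\le0$. Part (1) is Proposition \ref{scalar}.

Since $\|h\|_2=o(1)$, Lemma \ref{background} shows that $|\Rm|\le C\br^{-2}$ everywhere and $|\Rm|\ge c|\zeta^0|^{-1}$ on the bolts. For $t<0$, Lemma \ref{model} then gives $c|t|^{-m}\le\max|\Rm|\le C|t|^{-m}$, where the constants now depend on $\delta$.

On $\{\rho\ge\eta\}$ the slices converge smoothly as $t\to0$. For $|t|\ll\eta^2$ the rest of the slice has $16q$ components. Each has diameter at most $C\eta$, since $g$ is comparable to $G$ and any point can be joined radially to the region $r\ge\eta/2$. This applies to $t=0$ as well. So the completion of $M_0$ adds $16q$ points and is the Gromov--Hausdorff limit from both sides. Each spacetime is therefore a continuation.

For (2), consider the set $\{|\Rm|\ge t^{-m+1/4}\}\subset M^a_t$ for small $t>0$. It lies in a neighbourhood of the $16q$ points which shrinks as $t\to0$. By Lemma \ref{model}, near a flipped zero $|\Rm|\le C\ell^{-d}\le Ct^{-m+1/2}$, while over an unflipped zero $|\Rm|\ge ct^{-m}$ on the bolts. So the set converges to exactly $16(q-a)$ points. Slices with different $a$ cannot be isometric along any sequence $t\to0$.

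It remains to identify the manifolds. For $t\neq0$, the slice is a bundle over $S^1$ whose fibre is the Kummer surface. It is obtained by gluing in the copies of $X$ along the path $y\mapsto e^{\bj\theta(y)/2}$ in $Sp(1)/\pm1$, where $\theta=\arg\zeta^0(\cdot,t)$.

If $t<0$ or $a$ is even, this path is a loop. Every loop in $Sp(1)/\pm1$ is homotopic to one in the circle $\{e^{\mathbf i\phi}\}$, which acts on $X$ by isometries. So the bundle is trivial and the slice is $K3\times S^1$.

If $t>0$ and $a$ is odd, the monodromy is the identity away from the bolts and acts by $\bj$ on each bolt. The rational second homology of the fibre is spanned by the sixteen bolts and by six tori disjoint from them. The monodromy reverses the former and fixes the latter. The fibre is simply connected, so the Wang sequence gives $b_2=6$. This proves (3).\end{proof}

\begin{remark} The continuations with $a$ odd cannot be smooth limits of nonsingular flows starting near $g(-T)$, since they live on a different manifold. For even $a$ the diffeomorphism type gives no such obstruction. This suggests approximation by smooth flows as a possible selection principle.
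\begin{question} Suppose that a sequence of smooth Ricci flows on a closed manifold has uniformly bounded scalar curvature on a common time interval, and that the initial metrics converge smoothly. Is the limit determined by the limiting initial metric, even after its first singular time?\end{question}\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} S. Angenent and D. Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).
\bibitem{App} A. Appleton, \emph{Eguchi--Hanson singularities in $U(2)$-invariant Ricci flow}, arXiv:1903.09936.
\bibitem{Bam} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
\bibitem{BKl} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).
\bibitem{Biq} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).
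\bibitem{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, arXiv:1405.0056.
\bibitem{Coo} A. Cooper, \emph{A characterization of the singular time of the mean curvature flow}, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).
\bibitem{DO} A. Deruelle and T. Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075.
\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021).
\bibitem{KL} B. Kleiner and J. Lott, \emph{Singular Ricci flows I}, Acta Math. 219 (2017).
\bibitem{LW} H. Li and B. Wang, \emph{The extension problem of the mean curvature flow (I)}, Invent. Math. 218 (2019).
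\bibitem{OA1} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint, September 2026, github.com/openai/math.
\bibitem{Ses} N. \v{S}e\v{s}um, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).
\bibitem{Sto1} M. Stolarski, \emph{Existence of mean curvature flow singularities with bounded mean curvature}, Duke Math. J. 172 (2023).
\bibitem{Sto2} M. Stolarski, \emph{Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, Mem. Amer. Math. Soc. (2024).
\bibitem{SS} M. Stolarski and W.-B. Su, \emph{Existence of Lagrangian mean curvature flow singularities with bounded mean curvature}, arXiv:2611.06248.
\bibitem{Vel} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa 21 (1994).
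\bibitem{Zha} Z. Zhang, \emph{Scalar curvature behavior for finite-time singularity of K\"ahler--Ricci flow}, Michigan Math. J. 59 (2010).
\end{thebibliography}

\end{document}
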